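\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[mathscr]{euscript}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\ms}[1]{{\mathscr #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}

\title[Metastability of reaction-diffusion particle systems]
{Metastability and the Eyring--Kramers law for reaction-diffusion
particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the superposition of a fast stirring and a spin-flip
dynamics on the discrete torus. In every dimension, and for all strictly
positive local flip rates, we show that the transitions among the stable
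densities are described by a finite Markov chain. In dimension one, for
two wells and a large fixed diffusivity, we compute the rates of this
chain up to a factor $1+o(1)$. The proofs require neither reversibility
nor any knowledge of the stationary state.
\end{abstract}

\maketitle

\section{Introduction}

De Masi, Ferrari and Lebowitz introduced in \cite{dfl} a particle system,
often called the Glauber+Kawasaki model, in which a fast stirring is
added to a spin-flip dynamics. They proved that its density solves a
reaction-diffusion equation $\partial_t u=\alpha\Delta u+F(u)$. If $F$
has several stable zeros, the equation has several attractors, and the
particle system, being ergodic, has to tunnel among them. The process is
in general not reversible and its stationary state is not known. This
makes it a basic example of metastability out of equilibrium, for which
there are two questions: whether the tunneling is asymptotically
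Markovian, and what its rates are.

The model has mostly been studied through large deviations. The dynamical
principle was obtained in dimension one by Jona-Lasinio, Landim and Vares
\cite{jlv} and by Landim and Tsunoda \cite{lt}, and the static one by
Farf\'an, Landim and Tsunoda \cite{flt}. The last two articles assume that
the birth and death terms are concave. Tsunoda \cite{ts} deduced that the
mixing time is exponentially large if there are several wells, and that
hitting times of rare events are asymptotically exponential if there is
only one. Estimates of this kind leave an error $e^{o(N)}$ in the
transition times.

A second line of work relies on couplings. Brassesco et al.\ \cite{bpsv}
proved the ergodicity of an infinite system with metastable states, and
Hinojosa \cite{hi} obtained, for particular rates, the exponential law of
certain exit times from the domain of attraction of a stable density.
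Tanaka and Tsunoda \cite{tt} proved rapid mixing for attractive rates and
a strictly convex potential.

Sharp asymptotics for transition times, known as Eyring--Kramers laws,
are available for other dynamics. They have been proved for reversible
diffusions \cite{begk}, for the one-dimensional stochastic Allen--Cahn
equation \cite{ba,beg}, and for non-reversible diffusions whose stationary
state is an explicit Gibbs measure \cite{lms1,lm,ls}. Without this
structure, Bouchet and Reygner \cite{br} predicted that the prefactor
contains an integral along the optimal path. Formal expressions for it in
terms of Riccati equations are given in \cite{gsv}, and the optimal paths
of reacting lattice gases are examined heuristically in \cite{ms}. To our
knowledge, neither the reduction to a Markov chain for general rates nor
a sharp formula for any double-well rates has been proved for the
Glauber+Kawasaki model.

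Our starting point is the article \cite{bl} of Beltr\'an and Landim. It
shows that a metastable chain need not visit any given configuration of a
well, provided it mixes in the well much faster than it leaves it. It
also shows how to replace a function by its conditional expectation with
respect to a partition, at a cost measured by the $\mc H_{-1}$ norms of
the dynamics inside the cells, and it identifies the rates by inserting
equilibrium potentials in the martingale problem. Related criteria appear
in \cite{bg,lms2}, and are used in \cite{kl} to compute the mixing time
of a mean-field model. The theorems of \cite{bl} assume reversibility and
are stated in terms of the stationary state, so it is the method, and not
the statements, that we use.

We now describe the results. Let $n$ be the number of sites. Theorem
\ref{t1} states that, from any configuration, the process reaches a
mixture of local equilibria in a time $e^{o(n)}$. Theorem \ref{t2} deduces
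that the transition times are exponential and that the process follows a
finite Markov chain for all times. Both hold in any dimension, for any
number of wells, without attractivity, concavity or non-degeneracy. The
main observation is that two configurations which are macroscopically
close can be coupled with probability $e^{-o(n)}$, and that so poor a
coupling is enough.

Theorem \ref{t3} is the Eyring--Kramers law. It is restricted to
dimension one, to two non-degenerate wells, and to diffusivities $\alpha$
above a constant which depends only on the flip rates. The cells are now
the sets of configurations with a fixed number of particles. The stirring
relaxes in these cells on the same time scale on which the density moves.
The error made in averaging the rates is therefore bounded but does not
vanish. We compute it by means of an approximate equilibrium potential
which is Gaussian in the Fourier modes.

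\section{Notation and results}

Let $\bb T^d_N=(\bb Z/N\bb Z)^d$, $n=N^d$ and $E_N=\{0,1\}^{\bb T^d_N}$.
Denote by $\eta^x$ the configuration $\eta$ flipped at $x$, and by
$\eta^{x,y}$ the one in which $\eta_x$ and $\eta_y$ are exchanged. For a
cylinder function $\phi$, let $\phi_x$ be its translate by $x$, and
$\tilde\phi(\rho)$ its mean under the Bernoulli product measure of
density $\rho$. Fix $\alpha>0$ and a strictly positive cylinder function
$c$. Let $\eta(t)$ be the Markov chain with generator
$L_N=\alpha N^2L_K+L_G$, where
\[
L_Kf(\eta)=\sum_{\{x,y\}:\,x\sim y}[f(\eta^{x,y})-f(\eta)]\;,\qquad
L_Gf(\eta)=\sum_x c_x(\eta)\,[f(\eta^x)-f(\eta)]\;.
\]
We write $\bb P_\eta$, $\bb E_\eta$ for its law and expectation, $P_t$
for its semigroup, and $H_{\ms A}$ for the hitting time of $\ms A$.
Constants $C$ do not depend on $N$, and all estimates are meant for $N$
large.

Let $B(\rho)$ and $D(\rho)$ be the means of $(1-\eta_0)c$ and $\eta_0c$
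at density $\rho$, and let $F=B-D$. This is a polynomial with
$F(0)>0>F(1)$.

\smallskip\noindent{\bf A. The wells.} Let $\mc M$ be the set of
measurable functions $u:\bb T^d\to[0,1]$, where $\bb T=\bb R/\bb Z$. It
is compact for the weak topology, which is induced by the norm
$\|u\|=\sum_{k\in\bb Z^d}2^{-|k|}|\hat u(k)|$. A configuration is
identified with a step function in $\mc M$. Denote by $\Psi_tu$ the
solution of
\begin{equation}\label{pde}
\partial_tu=\alpha\Delta u+F(u)
\end{equation}
with initial condition $u$. Let $\rho_1<\dots<\rho_\kappa$ be the points
at which $F$ changes sign from positive to negative. Assume that
$\kappa\ge2$, and let $S=\{1,\dots,\kappa\}$. The basin
$\{u:\Psi_tu\to\rho_i\}$ is open in $\mc M$. Fix any compact neighborhood
$\mc K_i$ of $\rho_i$ contained in this basin, and set
\[
\ms E^i_N=E_N\cap\mc K_i\;,\qquad
\breve{\ms E}^i_N=\bigcup_{j\ne i}\ms E^j_N\;.
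\]

\smallskip\noindent{\bf B. Local equilibria.} The first result shows that
the wells are the only traps and that the process mixes in each of them.

\begin{theorem}\label{t1}
There exists $\mf c>0$ with the following property. Let
$\epsilon_N=e^{-\mf cn}$ and fix $0<\delta<\mf c$. There are times
$e^{\delta n/2}\le T_N\le e^{\delta n}$, probability measures $\pi^i_N$
on $\ms E^i_N$, and probability vectors $(a_j(\eta))_{j\in S}$, such that
\begin{equation}\label{min}
P_{T_N}(\eta,\xi)\;\ge\;(1-\epsilon_N)\sum_{j\in S}a_j(\eta)\,\pi^j_N(\xi)
\quad\text{for all }\eta,\xi\in E_N\;,
\end{equation}
and such that $a_i\ge1-\epsilon_N$ on $\ms E^i_N$.
\end{theorem}

\smallskip\noindent{\bf C. The reduced chain.} Fix $\delta$ as above.

\begin{theorem}\label{t2}
There are rates $r_N(i,j)\ge e^{-Cn}$, $i\ne j$, whose sums
$\lambda_N(i)=\sum_{j\ne i}r_N(i,j)$ are at most $2\epsilon_N/T_N$, such
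that the following holds uniformly in $\eta\in\ms E^i_N$.

{\rm (a)} Let $H=H_{\breve{\ms E}^i_N}$. Then
$\lambda_N(i)\,\bb E_\eta[H]=1+O(\epsilon_N)$ and, uniformly in $t\ge0$,
\[
\bb P_\eta\big[\lambda_N(i)H>t\,,\ \eta(H)\in\ms E^j_N\big]
=e^{-t}\,\frac{r_N(i,j)}{\lambda_N(i)}+O(\epsilon_N^{1/2})\;,\quad j\ne i\;.
\]

{\rm (b)} One can construct, together with $\eta(t)$, a Markov chain
$(Z_l)_{l\ge1}$ on $S$ with off-diagonal transition probabilities
$T_Nr_N(\cdot,\cdot)$, and a non-decreasing integer-valued clock
$\Lambda(t)$, with the following property. With probability
$1-O(\epsilon_N^{1/2})$, $Z_1=i$ and, for all $t\ge T_N$,
\[
|T_N\Lambda(t)-t|\le T_N+\epsilon_N^{1/2}t\;,\qquad
\int_{T_N}^t\mb 1\big\{\eta(s)\notin\ms E_N^{Z_{\Lambda(s)}}\big\}\,ds
\le2\epsilon_N^{1/2}t\;.
\]
\end{theorem}

Assertion (b) has no time horizon, so it covers all metastable time
scales at once. Let $X^N_t$ be the index of the last well visited up to
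time $t$.

\begin{corollary}\label{c1}
Suppose that $\theta_N\gg T_N$ and that $\theta_Nr_N(i,j)\to
r(i,j)<\infty$ for all $i\ne j$. Let $\eta(0)=\eta^N\in\ms E^i_N$. Then
$X^N_{t\theta_N}$ converges in the Skorohod topology to the Markov chain
$X_t$ with rates $r$ which starts from $i$. Moreover, for $t>0$,
\[
\lim_{N\to\infty}\Big\|P_{t\theta_N}(\eta^N,\cdot)
-\sum_{j\in S}P[X_t=j]\,\pi^j_N\Big\|_{\rm TV}=0\;.
\]
\end{corollary}

The hypothesis holds along subsequences for
$\theta_N^{-1}=\sum_i\lambda_N(i)$. For two wells, the rates also
determine the stationary state $\mu_N$ and the mixing time.

\begin{corollary}\label{c2}
Let $\kappa=2$ and $\theta_N^{-1}=r_N(1,2)+r_N(2,1)$. Then
$\mu_N(\ms E^1_N)=\theta_Nr_N(2,1)+o(1)$ and, for $t>0$,
\[
\max_\eta\|P_{t\theta_N}(\eta,\cdot)-\mu_N\|_{\rm TV}
=e^{-t}\max_{i=1,2}\mu_N(\ms E^i_N)+o(1)\;.
\]
\end{corollary}

\smallskip\noindent{\bf D. Sharp rates.} Assume now that
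\begin{equation}\tag*{\bf (H)}
\text{$d=1$, and $F$ has exactly three zeros $\rho_1<\rho_*<\rho_2$ in
$[0,1]$, all simple.}
\end{equation}
Let $\omega_j=4\pi^2j^2$, and define on $[\rho_1,\rho_2]$ the functions
$\chi(\rho)=\rho(1-\rho)$,
\[
U=\frac{B''}{B}-\frac{D''}{D}\;,\qquad
\Theta=\frac DB\,B'-\frac BD\,D'\;,\qquad
A_j=\alpha\omega_j\chi+\frac{B+D}2\;\cdot
\]
We show in Lemma \ref{ric} that, for $\alpha$ large, the Riccati equation
\begin{equation}\label{riccati}
F\,w_j'=2A_jF\,w_j^2+(2\Theta-F'-2\alpha\omega_j)\,w_j-U\;,\qquad j\ne0\;,
\end{equation}
has on $(\rho_1,\rho_*)\cup(\rho_*,\rho_2)$ a unique solution bounded by
$(1+\|U\|_\infty)/(\alpha\omega_j)$, and that the series below converges
uniformly. For $i=1,2$, let
\begin{gather*}
V_i=\int_{\rho_i}^{\rho_*}\log\frac{D(\rho)}{B(\rho)}\,d\rho\;,\\
\Gamma_i=\int_{\rho_i}^{\rho_*}\Big\{\frac{\chi U}2
+\sum_{j\ge1}\big(2A_jw_j+\chi U\big)\Big\}\,d\rho\;.
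\end{gather*}

\begin{theorem}\label{t3}
Assume {\bf (H)}. There exists $\alpha_0<\infty$, depending only on $c$,
such that for every fixed $\alpha\ge\alpha_0$, for $i=1,2$, and uniformly
in $\eta\in\ms E^i_N$,
\[
\bb E_\eta\big[H_{\breve{\ms E}^i_N}\big]=[1+o(1)]\,
\frac{2\pi}{\sqrt{|F'(\rho_i)|\,F'(\rho_*)}}\,
\sqrt{\frac{B(\rho_*)}{B(\rho_i)}}\;e^{\Gamma_i}\,e^{NV_i}\;.
\]
\end{theorem}

Without the factor $e^{\Gamma_i}$, this is the formula for a birth and
death chain with rates $NB$ and $ND$. The first term of $\Gamma_i$ comes
from the difference between canonical and grand canonical averages. The
series, which is $O(1/\alpha)$, comes from the long-range correlations
created during the transition.

Some lower bound on $\alpha$ is to be expected. If
$4\pi^2\alpha<F'(\rho_*)$, the constant profile $\rho_*$ has several
unstable directions, and the transition should go through a non-constant
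profile. We do not determine the optimal $\alpha_0$, and we do not compute
the rates for $d\ge2$.

\section{The macroscopic evolution}

We use the following standard facts on \eqref{pde}. By Duhamel's formula
and Gronwall's inequality, weak solutions with values in $[0,1]$ are
unique, $\Psi$ is continuous on $\bb R_+\times\mc M$, and $\Psi_t$ is
continuous from $\mc M$ to $C(\bb T^d)$ for $t>0$. The flow preserves the
order. Comparison with spatially constant solutions then shows that each
$\rho_i$ is Lyapunov stable in $\mc M$, that its basin is open, and that
it attracts the compact subsets of its basin uniformly. Finally,
\eqref{pde} is a gradient flow, so that every orbit accumulates at a
smooth stationary solution.

The next lemma is a form of the superexponential estimate of \cite{kov}.
Let $\Sigma$ be a finite set. Consider a chain $\zeta(t)$ on
$\Sigma^{\bb T^d_N}$ with generator $\alpha_NN^2L_K+L'$, where
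$\alpha_N\to\alpha$ and where the row and column sums of the jump rates of
$L'$ are at most $Cn$. Fix distinct $z_1,\dots,z_s\in\bb Z^d$, functions
$h_l:\Sigma\to[0,1]$ and $G\in C(\bb T^d)$. Let $h^\varepsilon_l(x)$ be
the average of $h_l(\zeta_{x+y})$ over $|y|_\infty\le\varepsilon N$, and
\[
W_\varepsilon=\frac1n\sum_xG(x/N)\Big\{\prod_lh_l(\zeta_{x+z_l})
-\prod_lh_l^\varepsilon(x)\Big\}\;.
\]

\begin{lemma}\label{rep}
Fix $t>0$. For $\varepsilon$ small, and from any initial state,
\[
P\Big[\,\Big|\int_0^tW_\varepsilon(\zeta(r))\,dr\Big|>\sqrt\varepsilon\,\Big]
\le e^{-n}\;.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the uniform measure, let $\nu(f^2)=1$, and set $\mc
D(f)=N^2\nu(f(-L_K)f)$. Expand the second product as an average over
$(y_1,\dots,y_s)$. Except for a fraction $o(1)$ of the terms, the points
$y_l$, $z_l$ are all distinct. The product $\sigma_x$ of the
transpositions $(x+z_l,x+y_l)$ then maps one monomial to the other, so
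the integral of their difference against $f^2\nu$ is at most
$2\|f\circ\sigma_x-f\|_{L^2(\nu)}$. The permutation $\sigma_0$ is a
product of at most $C\varepsilon N$ nearest-neighbor transpositions, and
$\sigma_x$ is its translate. Averaging over $x$,
\[
|\nu(W_\varepsilon f^2)|\le C\varepsilon\sqrt{\mc D(f)/n}+o(1)\;.
\]
As $\nu(fL'f)\le Cn$, the quadratic form of $\alpha_NN^2L_K+L'\pm
nW_\varepsilon/\varepsilon$ is bounded above by $Cn$, with $C$ independent
of $\varepsilon$. By the Feynman--Kac formula, the expectation of
$\exp\{\pm(n/\varepsilon)\int_0^tW_\varepsilon\}$ is at most
$|\Sigma|^ne^{Ctn}$. Apply Chebyshev's inequality.
\end{proof}

\begin{proposition}\label{hyd}
For all $T,r>0$ there exists $b>0$ such that
\[
\max_\eta\bb P_\eta\Big[\sup_{t\le T}\|\eta(t)-\Psi_t\eta\|>r\Big]\le e^{-bn}\;.
\]
\end{proposition}

\begin{proof}
Otherwise there is a subsequence, with $\eta^N\to u$, along which these
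events have probability $e^{-o(n)}$. Condition on them. Events of
exponentially small probability remain negligible. For smooth $G$, the
process $n^{-1}\sum_xG(x/N)\eta_x(t)$ has a bounded drift, and its
martingale part has jumps and bracket of order $1/n$. By Bernstein's
inequality, this martingale exceeds any fixed level before time $T$ with
exponentially small probability. The conditioned laws are thus tight, with
continuous limit paths. Expand $(1-2\eta_0)c$ in monomials, apply Lemma
\ref{rep}, and let $\varepsilon\to0$. Every limit path is a weak solution
of \eqref{pde} which starts from $u$, hence equals $\Psi_tu$. This
contradicts the conditioning.
\end{proof}

\begin{lemma}\label{sta}
There are $\mf c,T_0>0$ and closed balls $\mc B_i\subset\mc K_i$ centered
at $\rho_i$ with the following property, where $\ms D^i_N=E_N\cap\mc B_i$.
Starting from any $\eta\in\ms E^i_N$, with probability at least
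$1-e^{-2\mf cn}$, the process avoids $\breve{\ms E}^i_N$ during $[0,T_0]$,
stays in $\ms D^i_N$ during $[T_0,e^{2\mf cn}]$ and, if $\eta\in\ms
D^i_N$, stays in $\ms E^i_N$ during $[0,T_0]$.
\end{lemma}

\begin{proof}
Choose the radius $r$ so small that the orbits issued from $\mc B_i$ stay
at positive distance from $\mc M\setminus\mc K_i$. Choose $T_0$ such that
$\|\Psi_tu-\rho_i\|\le r/2$ for $u\in\mc K_i$ and $t\ge T_0$. The set
$\{\Psi_tu:u\in\mc K_i,\,t\le T_0\}$ is compact and disjoint from the other
$\mc K_j$. Apply Proposition \ref{hyd} on the intervals
$[lT_0,(l+2)T_0]$, $0\le l\le e^{2\mf cn}/T_0$, and take $\mf c$ small.
\end{proof}

Denote by $\Psi^{+\varepsilon}$ and $\Psi^{-\varepsilon}$ the flows
associated to the rates $c+\varepsilon(1-\eta_0)$ and
$c+\varepsilon\eta_0$, $0<\varepsilon<1$. On the time interval $[0,1]$,
the modified processes have relative entropy at most $C\varepsilon n$ with
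respect to the original one. Apply Proposition \ref{hyd} to them and use
the entropy inequality. We obtain that for every $u$ and every
neighborhood $\mc V$ of $\Psi_1^{\pm\varepsilon}u$,
\begin{equation}\label{kick}
\bb P_\eta[\eta(1)\in\mc V]\ge e^{-C\varepsilon n}
\quad\text{for all $\eta$ in a neighborhood of $u$,}
\end{equation}
where $C$ depends only on $c$.

\begin{lemma}\label{ent}
For every $\delta>0$ there exists $T$ such that, from any configuration,
the process hits $\cup_i\ms E^i_N$ before time $T$ with probability at
least $e^{-\delta n}$.
\end{lemma}

\begin{proof}
Call $u\in\mc M$ good if, for every $\delta$, the assertion holds for the
configurations in some neighborhood of $u$. By compactness, it is enough
to show that every $u$ is good. The points $\rho_i$ are good. By
Proposition \ref{hyd}, $u$ is good if its orbit accumulates at a good
point, so we only have to consider stationary solutions. By \eqref{kick},
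$u$ is good if $\Psi_1^{+\varepsilon}u$ is good for all small
$\varepsilon$, and similarly for $\Psi_1^{-\varepsilon}u$.

Let $z$ be a zero of $F$ with $F>0$ immediately to its right. The constant
$\Psi_1^{+\varepsilon}z$ flows to the next zero, which is either some
$\rho_i$ or a zero of the same kind. By induction, $z$ is good. The same
holds if $F<0$ immediately to the left of $z$. Hence all zeros of $F$ are
good.

For a non-constant stationary solution $u$ we use the sliding method
\cite{bn}. Let $M=\max u$. The equation gives $F(M)\ge0$, and the strong
maximum principle excludes $F(M)=0$. Let $z$ be the first zero of $F$
above $M$. For small $\varepsilon$, $u<\Psi_1^{+\varepsilon}u<z$
everywhere. Let $v$ be a stationary solution at which the orbit of
$\Psi_1^{+\varepsilon}u$ accumulates. By comparison, $u(\cdot+y)\le v\le z$
for all small $y$. Since $u$ is not constant, $\int v>\int u$, so $v$ is
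not a translate of $u$. The set $\{y:u(\cdot+y)\le v\}$ is closed, and it
is open by the strong maximum principle. It is therefore the whole torus,
and $M\le v\le z$. As $\int F(v)=0$ and $F>0$ on $[M,z)$, we have $v=z$.
Thus $\Psi_1^{+\varepsilon}u$ is good, and so is $u$.
\end{proof}

\section{Mixing inside the wells}

Construct the process from $n$ labels, one per site, which are permuted by
the stirring and carry the occupation variables. Each label has three
Poisson clocks. Two of them have rate $\underline c=\min c$, and set the
variable to $0$ and to $1$, respectively. The third has rate $\max c$, and
flips the variable with probability $(c_x-\underline c)/\max c$, where $x$
is the position of the label. Conditioning on the stirring, and
prescribing one ring for each label, we get
\begin{equation}\label{low}
P_t(\eta,\xi)\ge e^{-Cn}\;,\qquad t\ge1\;,\ \eta,\xi\in E_N\;.
\end{equation}

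\begin{proposition}\label{cou}
For every $\delta>0$ there exists $r>0$ such that $\|\eta-\xi\|\le r$
implies
\[
\|P_2(\eta,\cdot)-P_2(\xi,\cdot)\|_{\rm TV}\le1-e^{-\delta n}\;.
\]
\end{proposition}

\begin{proof}
Fix $0<\beta<\min\{1,1/\underline c\}$. Let $\mf d(t)$ be the fraction of
sites at which two copies $\eta(t)$, $\xi(t)$ differ.

\smallskip\noindent{\bf Claim A:} If $r$ is small, there are a coupling
and a deterministic time $t\le1$ such that $P[\mf d(t)\le\beta]\ge1/2$.

Let $h_+(x)=\eta_x(1-\xi_x)$ and $h_-(x)=\xi_x(1-\eta_x)$ indicate the two
types of discrepancies, and fix $K>0$. Let the copies flip independently.
Let them exchange simultaneously across each bond, unless the bond carries
two discrepancies of opposite types. Across such a bond they exchange
simultaneously at rate $\alpha N^2-K$, and each one exchanges alone at
rate $K$. The latter move removes two discrepancies. Since the flips
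create discrepancies at rate at most $Cn$,
\[
E\int_0^1\frac1n\sum_xh_+(x)\,h_-(x+e)\,dt\le\frac CK\;,
\]
where $e$ is a unit vector and $C$ does not depend on $K$.

For fixed $K$, Lemma \ref{rep} applies to the pair, with
$\Sigma=\{0,1\}^2$. We may thus replace the product by
$h^\varepsilon_+(x)h^\varepsilon_-(x)$, at a cost $\sqrt\varepsilon+o(1)$.
The difference $h^\varepsilon_+-h^\varepsilon_-$ is the block average of
$\eta(t)-\xi(t)$. By Proposition \ref{hyd}, applied to each copy, and by
the uniform continuity of the flow, it tends to zero in probability,
uniformly in $x$ and $t\le1$, as $N\to\infty$ and then $r\to0$. Finally,
\[
\mf d(t)^2\le\frac1n\sum_x(h^\varepsilon_++h^\varepsilon_-)^2
=\frac1n\sum_x\big\{4h^\varepsilon_+h^\varepsilon_-
+(h^\varepsilon_+-h^\varepsilon_-)^2\big\}\;.
\]
Choosing $K$, $\varepsilon$ and $r$, in this order, we make
$\int_0^1E[\mf d(t)^2]dt\le\beta^2/2$. This proves the claim.

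\smallskip
From that time on, use the same labels and the same clocks for both
copies. Suppose that $\mf d(t)\le\beta$. With probability at least
$e^{-C\beta n}(\underline c\,\beta)^{\beta n}$, during the next $\beta$
units of time each label carrying a discrepancy is set to $1$ exactly
once, and no other clock rings. The copies then coincide. It remains to
take $\beta$ small.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t1}.} Take $\mf c$ from Lemma
\ref{sta}. Let $t_N=e^{\delta n/2}$ and $\varepsilon=3e^{-2\mf cn}$. By
Lemma \ref{ent}, applied repeatedly with $\delta/4$, the process hits a
well before time $t_N/2$ except with superexponentially small probability.
Hence, by Lemma \ref{sta},
\begin{equation}\label{in}
\sum_jP_{t_N}(\eta,\ms D^j_N)\ge1-\varepsilon\ \text{ on }E_N\;,\qquad
P_{t_N}(\eta,\ms D^i_N)\ge1-\varepsilon\ \text{ on }\ms E^i_N\;.
\end{equation}

Let $r$ correspond to $\delta/4$ in Proposition \ref{cou}, and choose
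$T\ge T_0$ such that $\Psi_T\mc K_i$ lies within distance $r/4$ of
$\rho_i$. Couple two copies in rounds of length $T+2$: they run
independently for a time $T$, and are then coupled optimally. If both
start a round in $\ms E^i_N$, they coincide at its end with probability at
least $e^{-\delta n/4}/2$. By Lemma \ref{sta}, both start in $\ms E^i_N$
all rounds before $t_N$, except with probability $2e^{-2\mf cn}$.
Therefore,
\begin{equation}\label{mix}
\|P_{t_N}(\eta,\cdot)-P_{t_N}(\xi,\cdot)\|_{\rm TV}\le\varepsilon\;,
\qquad\eta,\xi\in\ms E^i_N\;.
\end{equation}

Let $K$ be the restriction of $P_{t_N}$ to $\ms D^i_N\times\ms D^i_N$. In
the spirit of \cite{bg}, let $\pi=\pi^i_N$ be its quasi-stationary
probability measure: $\pi K=\lambda\pi$. By \eqref{in} and \eqref{low},
$1-\varepsilon\le\lambda\le1$ and $\pi(\xi)\ge e^{-Cn}$ on $\ms D^i_N$.
Let $\Pi$ be the matrix whose rows all equal $\pi$, and let
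$R=K-\lambda\Pi$. As $\lambda\pi$ is an average of rows of $K$, the rows
of $R$ have $\ell^1$ norm at most $2\varepsilon$, by \eqref{mix}. Since
$\Pi R=0$ and $\Pi^2=\Pi$,
\[
K^m=\sum_{l=0}^{m-1}\lambda^{m-l}R^l\,\Pi+R^m\;.
\]
Fix $m$, independent of $N$, so large that $(2\varepsilon)^m\le\varepsilon
e^{-Cn}$. Then $K^m(\eta,\xi)\ge[1-(m+5)\varepsilon]\pi(\xi)$. In view of
\eqref{in}, the theorem holds with $T_N=(m+1)t_N$ and with $a_j(\eta)$
proportional to $P_{t_N}(\eta,\ms D^j_N)$. \qed

\section{The reduced chain}\label{red}

We write $T=T_N$, $\epsilon=\epsilon_N$, and apply to \eqref{min} the
splitting technique of \cite{an,nu}. Using independent uniform variables,
attach to each time $lT$, $l\ge1$, a mark $\mf m_l\in S\cup\{\partial\}$.
If $\eta((l-1)T)=\eta$ and $\eta(lT)=\xi$, the mark is $j\in S$ with
probability $(1-\epsilon)a_j(\eta)\pi^j_N(\xi)/P_T(\eta,\xi)$.

Given the history up to time $(l-1)T$, the event $\{\mf m_l=\partial\}$
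has probability $\epsilon$. Given this history and $\mf m_l=j$, the law of
$\eta(lT)$ is $\pi^j_N$. The successive marks which belong to $S$
therefore form a Markov chain $Z_1,Z_2,\dots$ Define
\[
r_N(i,j)=T^{-1}\,\bb P_{\pi^i_N}[Z_1=j]\;,\qquad j\ne i\;.
\]
Starting from $\ms E^i_N$, we have $\mf m_1=i$ with probability at least
$1-2\epsilon$. Thus $q:=T\lambda_N(i)\le2\epsilon$. The lower bound on the
rates follows from \eqref{low}, which gives $a_j\ge e^{-Cn}$.

\smallskip\noindent{\bf Proof of Theorem \ref{t2}.} Let
$M=\min\{l:Z_l\ne i\}$, and let $\sigma$ be the time at which the mark
$Z_M$ is attached. Given $Z_1=i$, the variable $M-1$ is geometric with
parameter $q$. It is independent of $Z_M$, whose law is
$r_N(i,\cdot)/\lambda_N(i)$. By Wald's identity, for every $\xi\in E_N$,
\begin{equation}\label{wald}
(1-\epsilon)\,\bb E_\xi[\sigma]=T\,\bb E_\xi[M]
=T+\frac{\bb P_\xi[Z_1=i]}{\lambda_N(i)}\le\frac2{\lambda_N(i)}\;\cdot
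\end{equation}

Clearly, $H\le\sigma$ and $TM\le\sigma$. Suppose that $\eta(H)\in\ms
E^j_N$, and let $l$ be the first integer such that $lT\ge H+T_0$. By Lemma
\ref{sta}, with conditional probability $1-O(\epsilon)$ no other well is
visited during $[H,H+3T]$, $\eta(lT)\in\ms E^j_N$ and $\mf m_{l+1}=j$. In
this case $\sigma\le H+3T$ and $Z_M=j$. Otherwise, restart at time
$(l+1)T$ and use \eqref{wald}. This yields $\lambda_N(i)\bb
E_\eta[\sigma-H]=O(\epsilon)$ and, by \eqref{wald} once more,
\[
\bb E_\eta\big|\lambda_N(i)H-qM\big|=O(\epsilon)\;,\qquad
\bb P_\eta\big[\eta(H)\notin\ms E_N^{Z_M}\big]=O(\epsilon)\;.
\]
Assertion (a) follows from the law of $(M,Z_M)$ and Markov's inequality.

For (b), let $\Lambda(t)$ be the number of marks in $S$ up to time $t$.
Let $I_l$ indicate that $\mf m_l=\partial$. Let $I'_l$ indicate that $\mf
m_l\in S$ and that the process leaves $\ms E_N^{\mf m_l}$ during
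$[lT,(l+1)T]$. As $\pi^j_N$ is carried by $\ms D^j_N$, Lemma \ref{sta}
shows that each of the two sequences is dominated by independent Bernoulli
variables of parameter $\epsilon$. By the maximal ergodic inequality, with
probability at least $1-2\sqrt\epsilon$ all their Ces\`aro means are
bounded by $\sqrt\epsilon$. Both estimates of (b) hold on this event. \qed

\smallskip\noindent{\bf Proof of Corollaries \ref{c1} and \ref{c2}.} By
assertion (a) and the strong Markov property, the successive states and
holding times of $X^N_{t\theta_N}$ converge in law to those of $X_t$, up
to the first absorbing state, whose holding time diverges. This is
convergence in the Skorohod topology. By \eqref{min}, at time
$t\theta_N-T$ the process is in a well with probability $1-o(1)$. A second
application of \eqref{min} gives the convergence in total variation.

Let $\kappa=2$, and pass to a subsequence along which
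$\theta_Nr_N(2,1)\to p$. By \eqref{min}, any initial law becomes at time
$T$ a mixture $a\pi^1_N+(1-a)\pi^2_N$, up to an error $\epsilon$. By the
first part, at time $t\theta_N$ it is, up to $o(1)$, the mixture with
weight $p+(a-p)e^{-t}$. For $\mu_N$, stationarity forces $a\to p$. The
distance to $\mu_N$ is thus $|a-p|e^{-t}+o(1)$, and the two wells realize
the extreme values of $a$. \qed

\section{Replacement lemmas}

In this section $d=1$, and all estimates are uniform in $0\le k\le N$. Let
$|\eta|$ be the number of particles and $\nu_k$ the uniform measure on the
cell $\{|\eta|=k\}$. On this cell, set $\rho=k/N$, $\chi=\chi(\rho)$,
$\bar\eta_x=\eta_x-\rho$ and $\bar\eta_I=\prod_{x\in I}\bar\eta_x$. Let
$\|f\|_0$ be the norm of $L^2(\nu_k)$, let $\mc
D_k(f)=N^2\nu_k(f(-L_K)f)$, and
\[
\|f\|_1^2=\|f\|_0^2+\mc D_k(f)\;,\qquad
\|R\|_{-1}=\sup\{\nu_k(Rf):\|f\|_1\le1\}\;.
\]
We use the spectral gap of the exclusion process \cite{qu}, and the bound
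obtained by writing a transposition as a product of adjacent ones:
\begin{equation}\label{gap}
\|f-\nu_k(f)\|_0^2\le C\,\mc D_k(f)\;,\qquad
\|f(\eta^{x,y})-f(\eta)\|_0^2\le \frac CN\,\mc D_k(f)\;.
\end{equation}

Let $m_s=\nu_k(\bar\eta_I)$, where $|I|=s$. Since $\sum_x\bar\eta_x=0$ and
$\bar\eta_x^2=\chi+(1-2\rho)\bar\eta_x$,
\[
(N-s)\,m_{s+1}=-s\,[\chi\,m_{s-1}+(1-2\rho)\,m_s]\;.
\]
Hence $m_2=-\chi/(N-1)$ and $|m_s|\le CN^{-s/2}$. It follows that
$|\nu_k(\bar\eta_I\bar\eta_{I'})|\le CN^{-|I\triangle I'|/2}$ for sets of
bounded size and, by Schur's test, that for fixed $s$,
\begin{equation}\label{l2}
\Big\|\sum_{|I|=s}a_I\,\bar\eta_I\Big\|_0^2\le C\sum_Ia_I^2\;.
\end{equation}

Fix a cylinder function $\phi$, and let $\Phi=\sum_x\phi_x$. Expand $\phi$
in the monomials $\bar\eta_I$. The coefficients are bounded, and those of
degree $s$ add up to $\tilde\phi^{(s)}(\rho)/s!$. In particular,
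\begin{equation}\label{ens}
\nu_k(\Phi)=N\tilde\phi(\rho)-\tfrac12\,\chi\,\tilde\phi''(\rho)+O(N^{-1/2})\;.
\end{equation}

The next two lemmas rest on the integration by parts used by Gon\c calves
and Jara \cite{gj} and by Jara and Menezes \cite{jm}. Let
$R=\sum_z(\eta_z-\eta_{z+1})G_z$, where $G_z$ does not depend on $\eta_z$,
$\eta_{z+1}$. Exchanging these two variables and using Schwarz inequality,
\begin{equation}\label{ibp}
\|R\|_{-1}^2\le\frac C{N^2}\sum_z\|G_z\|_0^2\;,\qquad
\nu_k(Rf^2)^2\le\frac{C\,\mc D_k(f)}{N^2}\sum_z\|G_zf\|_0^2\;.
\end{equation}
Such sums appear when the rightmost factor of a monomial is replaced by a
block average, through the identity
\begin{equation}\label{block}
\bar\eta_x-\frac1\ell\sum_{y=0}^{\ell-1}\bar\eta_{x+y}
=\sum_{y=0}^{\ell-2}\frac{\ell-1-y}{\ell}\,(\eta_{x+y}-\eta_{x+y+1})\;.
\end{equation}

\begin{lemma}\label{form}
For all $f$, $g$, we have $|\nu_k([\Phi-\nu_k(\Phi)]fg)|\le
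C\|f\|_1\|g\|_1$.
\end{lemma}

\begin{proof}
We first consider $Y=N^{-1/2}\sum_xa_x\bar\eta_{x+I}$, where $|a_x|\le1$
and $I$ is a fixed non-empty set, and show that
\begin{equation}\label{hardy}
\|Yf\|_0\le C\|f\|_1\;.
\end{equation}
Assume that $0\in I$, and write $\bar\eta_x=N^{-1}\sum_y(\eta_x-\eta_y)$
in one of the two factors $Y$ of $\nu_k(Y^2f^2)$. As $|Y|\le\sqrt N$, the
terms with $y\in x+I$ contribute at most $C\|f\|_0^2$. In each remaining
term exchange $\eta_x$ and $\eta_y$, and denote the exchanged functions by
a prime. The term is bounded by $N^{-3/2}\nu_k(|Y'f'^2-Yf^2|)$. Now,
\[
Y'f'^2-Yf^2=(Y'f'+Yf)(f'-f)+(Y'-Y)ff'\;,
\]
and $|Y'-Y|\le CN^{-1/2}$. Summing over $x$, $y$ and using \eqref{gap}, we
get $\|Yf\|_0^2\le C\|f\|_0^2+C\|Yf\|_0\mc D_k(f)^{1/2}$, which proves
\eqref{hardy}.

By polarization, we may take $g=f$. The part of degree one of $\Phi$
vanishes on the cell. By \eqref{ens}, it is thus enough to estimate
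$\nu_k(f^2\sum_x\bar\eta_{x+I}\bar\eta_x)$ for a non-empty set
$I\subset[-b,-1]$. Use \eqref{block} with $\ell=N-b$. The block avoids
$x+I$, and its average is $O(1/N)$ because $\sum_y\bar\eta_y=0$. The sum is
therefore $O(1)+\sum_z(\eta_z-\eta_{z+1})G_z$, where each $N^{-1/2}G_z$
has the form of $Y$. Apply \eqref{ibp} and \eqref{hardy}.
\end{proof}

For $j\ge1$, let $e_j(u)=\sqrt2\cos(2\pi ju)$ and
$e_{-j}(u)=\sqrt2\sin(2\pi ju)$. For $j\neq 0$, set
$Y_j=N^{-1/2}\sum_xe_j(x/N)\,\eta_x$.

\begin{lemma}\label{bgp}
For fixed $j\ne0$ and $J\ge1$, and with $C$ independent of $J$,
\begin{gather*}
\Big\|\frac1{\sqrt N}\sum_xe_j(x/N)\,\phi_x-\tilde\phi'(\rho)\,Y_j\Big\|_{-1}=o(1)\;,\\
\Big\|\Phi-\nu_k(\Phi)-\frac{\tilde\phi''(\rho)}2
\sum_{0<|j|\le J}(Y_j^2-\chi)\Big\|_{-1}\le\frac C{\sqrt J}+o(1)\;.
\end{gather*}
\end{lemma}

\begin{proof}
We treat each monomial of $\phi$ separately. Let $\ell=\lfloor
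N^{2/3}\rfloor$. In the first assertion, the part of degree zero vanishes,
and the part of degree one equals $\tilde\phi'(\rho)Y_j+o(1)$. In a
monomial of higher degree, replace the rightmost factor by its block
average. By \eqref{ibp} and \eqref{l2}, the error has squared norm at most
$C\ell/N^2$. By \eqref{l2}, what remains has squared $L^2$ norm at most
$C/\ell$.

We turn to the second assertion. In a monomial of degree at least three,
replace the rightmost factor by the average over the block on its right,
and then the leftmost factor by the average over the block on its left.
By \eqref{ibp} and \eqref{l2}, the two errors have squared norms at most
$C\ell/N$ and $C/N$, and what remains has squared $L^2$ norm at most
$CN/\ell^2$. We used here that a factor at bounded distance from $x$ is
kept, so that each set $I$ in \eqref{l2} arises from a bounded number of
terms. All three bounds vanish.

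For the degree two, fix $b\ge1$. On the cell,
$\sum_x\bar\eta_x^2=N\chi=-\sum_{x\ne y}\bar\eta_x\bar\eta_y$. Hence,
\[
\sum_x\bar\eta_x\bar\eta_{x+b}+\chi-\sum_{0<|j|\le J}(Y_j^2-\chi)
=\sum_x\sum_{y=1}^{N-1}K(y)\,\bar\eta_x\bar\eta_{x+y}\;,
\]
where
\[
K(y)=\frac{\mb 1\{y=b\}+\mb 1\{y=N-b\}}2
-\frac1N\sum_{|j|\le J}\cos\frac{2\pi jy}N\;\cdot
\]
Let $\bar K(y)=K(1)+\dots+K(y)$, and sum by parts in $y$. Since $\bar
K(N-1)=(2J+1)/N$, the boundary term vanishes in $L^2$. The rest has the
form required in \eqref{ibp}, with $G_z=\sum_{y=1}^{N-2}\bar
K(y)\bar\eta_{z-y}$. Its squared norm is at most $CN^{-1}\sum_y\bar
K(y)^2$, and
\[
\frac1N\sum_y\bar K(y)^2\;\to\;\int_0^1\Big(\frac12-u
-\sum_{j=1}^J\frac{\sin2\pi ju}{\pi j}\Big)^2du
=\sum_{j>J}\frac1{2\pi^2j^2}\;\cdot
\]
Together with \eqref{ens}, this completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t3}}

The statement is invariant under the exchange of particles and holes, so
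we take $i=1$. In this section constants $C$ depend only on $c$. In
particular they do not depend on $\alpha$, while the terms $o(1)$ may. The
value of $\alpha_0$ is increased finitely many times.

\begin{lemma}\label{ric}
For $\alpha\ge\alpha_0$, equation \eqref{riccati} has a unique solution
bounded by $(1+\|U\|_\infty)/(\alpha\omega_j)$. Moreover, $|2A_jw_j+\chi
U|\le C/(\alpha\omega_j)$.
\end{lemma}

\begin{proof}
Parametrize each of the two intervals by a solution $\rho(t)$, $t\in\bb
R$, of $\dot\rho=F(\rho)$. The bounded solutions of \eqref{riccati} are
the fixed points of
\[
w\;\mapsto\;\int_{-\infty}^te^{-2\alpha\omega_j(t-s)}
\big\{2A_jFw^2+(2\Theta-F')w-U\big\}(s)\,ds\;.
\]
Since $A_j\le C\alpha\omega_j$, for large $\alpha$ this map is a
contraction of the ball in question. The bounded function
$v=\alpha\omega_jw_j+U/2$ satisfies $|\dot v+2\alpha\omega_jv|\le C$, so
that $|v|\le C/(\alpha\omega_j)$. Finally, $2A_jw_j+\chi U=2\chi
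v+(B+D)w_j$.
\end{proof}

\noindent{\bf The averaged chain.} Let $\mb B=\sum_x(1-\eta_x)c_x$ and
$\mb D=\sum_x\eta_xc_x$, and let $b_k=\nu_k(\mb B)$, $d_k=\nu_k(\mb D)$.
Define $p_k$ by $p_0=1$ and $p_kb_k=p_{k+1}d_{k+1}$. Set $k_0=\lfloor
N\rho_1/2\rfloor$, $k_1=\lfloor N\rho_1\rfloor$, $k_2=\lfloor
N\rho_2\rfloor$, and
\[
\mc R_N=\sum_{k=k_1}^{k_2-1}\frac1{p_kb_k}\;\cdot
\]
By \eqref{ens}, $\log(b_k/d_k)=\log(B/D)-\chi U/(2N)+o(1/N)$, uniformly
for $\rho=k/N$ in compact subsets of $(0,1)$. Since
$p_kb_k/(p_{k-1}b_{k-1})=b_k/d_k$, the trapezoidal rule gives
\[
\log\frac{p_kb_k}{p_{k_1}b_{k_1}}=N\int_{\rho_1}^\rho\log\frac BD
-\int_{\rho_1}^\rho\frac{\chi U}2+\frac12\log\frac{B(\rho)}{D(\rho)}+o(1)\;.
\]
At a zero of $F$, the derivative of $\log(B/D)$ is $F'/B$. Fix
$\varepsilon_0>0$ such that
$2\varepsilon_0<\min\{\rho_1,\rho_*-\rho_1,\rho_2-\rho_*\}$. By Laplace's
method, the sum $\mc R_N$ is concentrated at $k/N=\rho_*$, and
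\begin{equation}\label{bd}
\mc R_N\sum_{|k/N-\rho_1|\le\varepsilon_0}p_k\;\sim\;
\frac{2\pi\sqrt{B(\rho_*)/B(\rho_1)}}{\sqrt{|F'(\rho_1)|F'(\rho_*)}}\,
\exp\Big\{NV_1+\int_{\rho_1}^{\rho_*}\frac{\chi U}2\Big\}\;.
\end{equation}

\smallskip\noindent{\bf The Green function.} Let $H$ be the hitting time
of $\{|\eta|\ge k_2\}$. Define $g$ by
\[
\bb E_{\nu_{k_1}}\Big[\int_0^H\mb 1\{\eta(t)=\xi\}\,dt\Big]
=\mc R_N\,p_k\,\nu_k(\xi)\,g(\xi)\;,\qquad k=|\xi|\;.
\]
Thus $g=0$ on $\{|\eta|\ge k_2\}$. For every function $f$ which vanishes
on this set, Dynkin's martingale stopped at $H$ gives
\begin{equation}\label{mar}
\sum_kp_k\,\nu_k(g\,L_Nf)=-\,\mc R_N^{-1}\,\nu_{k_1}(f)\;.
\end{equation}
Let $\bar g_k=\nu_k(g)$ and $\mf e_k=\mc D_k(g)^{1/2}$. For $k<k_2$, take
$f=\mb 1\{|\eta|\le k\}$ in \eqref{mar} and divide by $p_kb_k$:
\[
\frac{\nu_k(g\,\mb B)}{b_k}-\frac{\nu_{k+1}(g\,\mb D)}{d_{k+1}}
=\iota_k\;,\qquad\text{where }\ \iota_k=\frac{\mb 1\{k\ge k_1\}}{\mc R_N\,p_kb_k}\;\cdot
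\]
Note that $\sum_{k<k_2}\iota_k=1$. By Lemma \ref{form}, applied to the
functions $1$ and $g-\bar g_k$, and by \eqref{gap},
\begin{equation}\label{flux}
|\bar g_k-\bar g_{k+1}-\iota_k|\le
C\Big(\frac{\mf e_k}{b_k}+\frac{\mf e_{k+1}}{d_{k+1}}\Big)\;.
\end{equation}

\begin{lemma}\label{ene}
For $\alpha\ge\alpha_0$, we have $N^{-1}\sum_{k\ge k_0}\{\nu_k(g^2)+\mf
e_k^2\}\le C$.
\end{lemma}

\begin{proof}
Let $v_k=p_k/p_{k_0}$ for $k\le k_0$, and $v_k=1$ for $k\ge k_0$. Set
\[
\mb E=\frac1N\sum_kv_k\,\mf e_k^2\;,\qquad \mb M=\frac1N\sum_kv_k\,\nu_k(g^2)\;.
\]

\noindent{\bf Claim A:} $\mb M\le C(1+\mb E)$.

For $k_0\le k\le k_2$, the rates $b_k$ and $d_k$ are of order $N$. Summing
\eqref{flux} and using that $\bar g_{k_2}=0$, we get $\bar g_k\le1+C\sqrt{\mb
E}$ in this range. For $k<k_0$, the ratio $v_k/v_{k+1}=d_{k+1}/b_k$ is
bounded by a constant $\beta^2<1$, because $D<B$ on $[0,\rho_1/2]$. By
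\eqref{flux},
\[
\sqrt{v_k}\,\bar g_k\le\beta\sqrt{v_{k+1}}\,\bar g_{k+1}
+C\big(\sqrt{v_k}\,\mf e_k+\sqrt{v_{k+1}}\,\mf e_{k+1}\big)\;.
\]
Hence $\sum_{k<k_0}v_k\bar g_k^2\le C\bar g_{k_0}^2+CN\mb E$. The claim
follows from \eqref{gap}.

\smallskip\noindent{\bf Claim B:} $\alpha\mb E\le C(1+\mb M+\mb E)$.

For $|\eta|=k$, let $m(\eta)=p_k\nu_k(\eta)$ and $q(\eta)=v_k/p_k$. Take
$f=qg$ in \eqref{mar}. In the spin-flip part use that
$2g(\eta)g(\eta^x)\le g(\eta)^2+g(\eta^x)^2$, and change variables in the
last term. This gives
\[
\alpha N\mb E\le\frac{\bar g_{k_1}}{\mc R_N\,p_{k_1}}
+\frac12\sum_{k<k_2}v_k\,\nu_k(Wg^2)\;,
\]
where
\[
W=\frac{L_Gq}{q}+\sum_x\Big\{\frac{m(\eta^x)}{m(\eta)}\,c_x(\eta^x)-c_x(\eta)\Big\}\;.
\]
The addition of a particle multiplies $m$ by
$[b_k/(N-k)]\,[(k+1)/d_{k+1}]$. It multiplies $q$ by $1$ if $k<k_0$, and
by $d_{k+1}/b_k$ if $k_0\le k<k_2$. These factors are bounded above and
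below. On each cell, $W$ is thus a linear combination, with bounded
coefficients, of four fixed sums of the form $\Phi$.

The second term of $W$ has mean zero under $\nu_k$, by definition of
$p_k$. The mean of the first one is $0$ for $k<k_0$, it is
$d_{k_0+1}-b_{k_0}<0$ for $k=k_0$, and it is $d_{k+1}-d_k+b_{k-1}-b_k\le
C$ for $k>k_0$. By Lemma \ref{form}, $\nu_k(Wg^2)\le C\{\nu_k(g^2)+\mf
e_k^2\}$. As $\mc R_Np_{k_1}\to\infty$ and $\bar g_{k_1}\le1+C\sqrt{\mb
E}$, Claim B is proved.

\smallskip
The two claims give $\alpha\mb E\le C(1+\mb E)$. Hence $\mb E\le1$ and
$\mb M\le C$ if $\alpha_0$ is large.
\end{proof}

By \eqref{flux} and Lemma \ref{ene}, the increments of $\bar
g_k+\sum_{l<k}\iota_l$ between $k$ and $k'$ in $[k_0,k_2]$ are bounded by
$C(|k-k'|/N)^{1/2}$. Every subsequence has therefore a further one along
which
\begin{equation}\label{lim}
\bar g_{\lfloor N\rho\rfloor}\to\mf g(\rho)\quad\text{locally uniformly on }
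[\rho_1/2,\rho_2]\setminus\{\rho_*\}\;.
\end{equation}
The function $\mf g$ is continuous except at $\rho_*$, and
\begin{equation}\label{jump}
\mf g(\rho_*-)-\mf g(\rho_*+)=1\;,\qquad\mf g(\rho_2)=0\;.
\end{equation}

\smallskip\noindent{\bf The approximate equilibrium potential.} To compute
$\mf g(\rho_1)$, we insert in \eqref{mar} a function which is almost
harmonic. Fix $J\ge3$, and write $y=(y_j)_{0<|j|\le J}$. For a smooth
function $\varphi(\rho,y)$, let
\begin{gather*}
\mf L_J\varphi=-\partial_\rho(F\varphi)+\sum_{0<|j|\le J}
\Big\{A_j\partial_j^2\varphi+(\Theta-\alpha\omega_j)\,y_j\partial_j\varphi
-\frac{FU}2(y_j^2-\chi)\,\varphi\Big\}\;,\\
[\varphi]^2=\sup_{\rho,y}\Big\{\varphi^2+\sum_j\omega_j(\partial_j\varphi)^2\Big\}\;.
\end{gather*}
We regard such functions as functions on $E_N$, by setting
$\rho=|\eta|/N$ and $y_j=Y_j(\eta)$.

\begin{lemma}\label{gen}
Let $\varphi$ be smooth, with compact support in
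$(\rho_1,\rho_2)\times\bb R^{2J}$, and let $f=\varphi/p_{|\eta|}$. Then,
uniformly over the cells,
\[
\|p_k\,L_Nf-\mf L_J\varphi\|_{-1}\le C\,[\varphi]\,J^{-1/2}+o(1)\;.
\]
\end{lemma}

\begin{proof}
An exchange changes each $Y_j$ by $O(N^{-3/2})$. By Taylor's formula and
the orthogonality of the discrete gradients of the $e_j$,
$N^2\sum_z[\varphi(\eta^{z,z+1})-\varphi(\eta)]^2\le[\varphi]^2+o(1)$. By
the product rule and duality,
\begin{equation}\label{mul}
\|\varphi R\|_{-1}\le\{C[\varphi]+o(1)\}\,\|R\|_{-1}\;,
\end{equation}
and the same holds for the derivatives of $\varphi$. Also, by \eqref{l2},
$N^{-1}\sum_xG(x/N)\phi_x-\tilde\phi(\rho)\int G$ vanishes in $L^2(\nu_k)$
for every continuous $G$.

Since $N^2L_KY_j=-[\omega_j+o(1)]Y_j$, a second order expansion shows
that, up to an error which vanishes in $L^2(\nu_k)$, the stirring
contributes
\[
\alpha\sum_j\omega_j\big(\chi\,\partial_j^2\varphi-y_j\partial_j\varphi\big)\;.
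\]

Let $s_+=p_k/p_{k+1}=D/B+o(1)$ and $s_-=p_k/p_{k-1}=B/D+o(1)$, and set
$\hat c_x=[s_+(1-\eta_x)+s_-\eta_x]\,c_x$. Then
\[
p_kL_Gf=\sum_x\hat c_x\,[\varphi(\eta^x)-\varphi(\eta)]
+\big\{(s_+-1)\mb B+(s_--1)\mb D\big\}\,\varphi\;.
\]
A flip at $x$ changes $\rho$ by $(1-2\eta_x)/N$ and $Y_j$ by
$(1-2\eta_x)e_j(x/N)/\sqrt N$. Expand the sum to second order. By the
first assertion of Lemma \ref{bgp} and by \eqref{mul}, up to an error
which vanishes in the norm $\|\cdot\|_{-1}$, it equals
\[
-F\,\partial_\rho\varphi+\sum_j\Big\{\Theta\,y_j\partial_j\varphi
+\frac{B+D}2\,\partial_j^2\varphi\Big\}\;.
\]
The coefficient of $\varphi$ in the last term has mean
$d_{k+1}-b_k+b_{k-1}-d_k=-F'(\rho)+o(1)$, by \eqref{ens}. Moreover,
$(D/B-1)B''+(B/D-1)D''=-FU$. By the second assertion of Lemma \ref{bgp},
the centered coefficient is within $CJ^{-1/2}+o(1)$ of
$-(FU/2)\sum_j(Y_j^2-\chi)$. Apply \eqref{mul} and add the contributions.
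\end{proof}

\begin{lemma}\label{amp}
For $\alpha\ge\alpha_0$, every limit \eqref{lim} satisfies
\[
\mf g(\rho_1)=\exp\int_{\rho_1}^{\rho_*}\sum_{j\ge1}(2A_jw_j+\chi U)\,d\rho\;.
\]
\end{lemma}

\begin{proof}
Let $\mf a_J(\rho)=\int_{\rho_*}^\rho\sum_{j=1}^J(2A_jw_j+\chi U)$. By
Lemma \ref{ric}, these functions converge uniformly to a continuous
function $\mf a$. Define
\[
\psi_J(\rho,y)=\exp\Big\{\mf a_J(\rho)+\frac{F(\rho)}2
\sum_{0<|j|\le J}w_j(\rho)\,y_j^2\Big\}\;.
\]
Then $\mf L_J(\psi_J/F)=0$ away from the zeros of $F$. Indeed, the
coefficient of $y_j^2$ vanishes by \eqref{riccati}, and the constant term
vanishes by definition of $\mf a_J$.

Let $Q=\sum_jy_j^2/\omega_j$. By Lemma \ref{ric}, if $\alpha_0$ is large,
\begin{equation}\label{psi}
|\log\psi_J-\mf a_J|\le C\,|F|\,Q/\alpha\le Q/8\;.
\end{equation}
Let $\vartheta:\bb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and
to $0$ on $[2,\infty)$. Set $\hat\psi_J=\psi_J\,\vartheta(Q/\log J)$, so
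that $\hat\psi_J\le CJ^{1/4}$. Let $I$ be one of the intervals
$(\rho_1,\rho_*)$, $(\rho_*,\rho_2)$. Fix $\zeta\in C^\infty_c(I)$, and let
$\varphi=\zeta\hat\psi_J/F$. With constants $C'$ which may depend on
$\zeta$ and $\alpha$, but not on $J$,
\[
[\varphi]\le C'J^{1/4}\sqrt{\log J}\;,\qquad
|\mf L_J\varphi+\zeta'\hat\psi_J|\le C'J^3\,\mb 1\{Q\ge\log J\}\;.
\]
The first bound holds because $\sum_j\omega_j(\partial_j\log\psi_J)^2$ and
$\sum_j\omega_j(\partial_jQ)^2$ are at most $CQ$. The second one collects
the terms in which $\vartheta$ is differentiated, and uses that
$\sum_jy_j^2\le CJ^2\log J$ on the support of $\varphi$.

By the central limit theorem for sampling without replacement, if
$k/N\to\rho\in(0,1)$, the law of $(Y_j)_{0<|j|\le J}$ under $\nu_k$
converges to that of independent centered Gaussians of variance
$\chi(\rho)\le1/4$. Under this law, $E[e^{20Q}]\le C$ uniformly in $J$. In
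the corresponding $L^2$ norm we thus have, by \eqref{psi},
\[
\|\mf L_J\varphi+\zeta'e^{\mf a_J}\|_{L^2}\le C\,|\zeta'F|+C'J^{-7}\;.
\]
The function on the left is bounded and continuous. Hence the same bound
holds in $L^2(\nu_k)$, up to an error $o(1)$ which is uniform in $k$.

Insert $f=\varphi/p_{|\eta|}$ in \eqref{mar}. The right hand side
vanishes. Divide by $N$, and use Lemma \ref{gen}, the previous bound,
Schwarz inequality and Lemma \ref{ene}. Letting $N\to\infty$ along the
subsequence, and then $J\to\infty$, we obtain
\[
\Big|\int_I\zeta'\,e^{\mf a}\,\mf g\,d\rho\Big|
\le C\Big(\int_I(\zeta'F)^2\,d\rho\Big)^{1/2}\;.
\]
Choose $\zeta$ equal to $1$ at distance at least $\varepsilon$ from the
endpoints of $I$, with $|\zeta'|\le C/\varepsilon$. Since $F$ vanishes at
these endpoints, the right hand side is $O(\sqrt\varepsilon)$. Therefore
$e^{\mf a}\mf g$ has the same limit at both ends of $I$. For
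$I=(\rho_*,\rho_2)$, \eqref{jump} gives $\mf g(\rho_*+)=0$, so that $\mf
g(\rho_*-)=1$. For $I=(\rho_1,\rho_*)$, we conclude that $\mf
g(\rho_1)=e^{-\mf a(\rho_1)}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t3}.} Let $\ms
A=\{\eta:|\,|\eta|/N-\rho_1|\le\varepsilon_0\}$. By definition of $g$,
\[
\bb E_{\nu_{k_1}}\Big[\int_0^H\mb 1\{\eta(t)\in\ms A\}\,dt\Big]
=\mc R_N\sum_{|k/N-\rho_1|\le\varepsilon_0}p_k\,\bar g_k\;.
\]
The weights $p_k$ in this sum concentrate at $k/N=\rho_1$. By \eqref{bd},
\eqref{lim} and Lemma \ref{amp}, the right hand side is asymptotic to the
expression in the theorem. It remains to compare the left hand side with
$\bb E_\eta[H_{\ms E^2_N}]$.

By Duhamel's formula,
\[
\Big\|\Psi_su-\int u\Big\|_\infty\le s\,\|F\|_\infty
+\Big\|e^{\alpha s\Delta}u-\int u\Big\|_\infty\;.
\]
This is at most $\varepsilon_0$ for all $u\in\mc M$ if we take $s$ small
and then $\alpha_0$ large. The compact sets $\{\int
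u\le\rho_1+\varepsilon_0\}$ and $\{\int u\ge\rho_2-\varepsilon_0\}$ thus
lie in the basins of $\rho_1$ and $\rho_2$. Add them to $\mc K_1$ and $\mc
K_2$, and apply Theorems \ref{t1} and \ref{t2} to the enlarged wells. Let
$\hat H$ be the hitting time of the second one, and $\hat\lambda$ the
rate from the first to the second.

Let $H'$ stand for $H$ or for $H_{\ms E^2_N}$, so that $\hat H\le H'$.
Starting from the enlarged second well, $H'\le T_N$ with probability
$1-o(1)$, uniformly. For $H_{\ms E^2_N}$ this follows from Proposition
\ref{hyd}. For $H$, note that $\Psi_1^{+\varepsilon}\rho_2>\rho_2$. By
Proposition \ref{hyd} and \eqref{kick}, $H$ occurs within a bounded time
with probability at least $e^{-C\varepsilon N}/2$, for any small
$\varepsilon$. By Lemma \ref{sta}, the attempt can be repeated up to time
$T_N\ge e^{\delta N/2}$. Consequently, for all $\eta$,
\[
\bb E_\eta[\hat H]\le\bb E_\eta[H']\le\bb E_\eta[\hat H]+T_N
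+o(1)\max_\xi\bb E_\xi[H']\;.
\]
By \eqref{wald}, $\max_\xi\bb E_\xi[\hat H]\le3/\hat\lambda$, and
$T_N\hat\lambda\to0$. By Theorem \ref{t2}(a), both $\bb E_\eta[H]$ and
$\bb E_\eta[H_{\ms E^2_N}]$ are then asymptotic to $1/\hat\lambda$,
uniformly on the enlarged first well. This well contains $\ms E^1_N$ and
carries $\nu_{k_1}$.

Finally, from any configuration, the process is at time $T_N$ in one of
the enlarged wells with probability $1-o(1)$. By the previous paragraph,
Lemma \ref{sta} and Proposition \ref{hyd},
\[
\max_\xi\bb P_\xi\big[H>2T_N\,,\ \eta(2T_N)\notin\ms A\big]=o(1)\;.
\]
By the Markov property, the mean time spent outside $\ms A$ before $H$ is
at most $2T_N+o(1)\,\bb E_{\nu_{k_1}}[H]$. This is negligible compared
with $1/\hat\lambda$, and the theorem is proved. \qed

\section{An application}

Consider the original model of \cite{dfl}: $d=1$, $\sigma_x=2\eta_x-1$ and
\[
c(\eta)=1-\gamma\,\sigma_0(\sigma_{-1}+\sigma_1)+\gamma^2\sigma_{-1}\sigma_1\;,
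\qquad 1/2<\gamma<1\;.
\]
In terms of $m=2\rho-1$, we have $B=(1-m)(1+\gamma m)^2/2$ and
$D=(1+m)(1-\gamma m)^2/2$, so that $F=(2\gamma-1)m-\gamma^2m^3$. Condition
{\bf (H)} holds, with zeros at $m=0$ and $m=\pm\sqrt{2\gamma-1}/\gamma$.

The dynamics is invariant under the exchange of particles and holes. For
symmetric wells, Theorem \ref{t2}(a) thus gives $r_N(1,2)\sim r_N(2,1)$.
Let $\mf T_N=1/r_N(1,2)$. By Corollaries \ref{c1} and \ref{c2}, for every
$\alpha>0$, the process $X^N_{t\mf T_N}$ converges to the chain which
jumps between the two wells at rate one. The mixing time at level
$\varepsilon<1/2$ is asymptotic to $(\mf T_N/2)\log(1/(2\varepsilon))$.

A direct computation gives $F'(\rho_*)=2(2\gamma-1)$,
$F'(\rho_i)=-4(2\gamma-1)$, $B(\rho_*)=1/2$,
$B(\rho_i)=(1-\gamma)^2/\gamma$ and
$V_i=\gamma^{-1}\log(2-2\gamma)+\log[\gamma/(1-\gamma)]$. Hence, by
Theorem \ref{t3}, for $\alpha\ge\alpha_0(\gamma)$,
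\[
\mf T_N=[1+o(1)]\,\frac{\pi\sqrt\gamma\;e^{\Gamma_1}}{2(2\gamma-1)(1-\gamma)}\,
\Big(\frac{\gamma\,(2-2\gamma)^{1/\gamma}}{1-\gamma}\Big)^{N}\;.
\]

\end{document}
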